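\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\title[Stable intrinsic ergodicity]{Stable intrinsic ergodicity and entropy rigidity\\ of toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

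\begin{document}

\begin{abstract}
We prove that every smooth diffeomorphism close to an ergodic toral automorphism with two-dimensional
center has a unique measure of maximal entropy. For irreducible ergodic automorphisms, with center of any
dimension, a nearby diffeomorphism either is conjugate to the automorphism or has strictly larger
topological entropy.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Berg~\cite{Ber69}, from the late 1960s, states that Haar measure is the only measure of
maximal entropy of an ergodic automorphism $A$ of the torus $\TT^d$. Systems with exactly one measure of
maximal entropy are called \emph{intrinsically ergodic}. When $A$ is hyperbolic, structural stability
passes this property on to every nearby diffeomorphism $f$, and the topological entropy $h(f)$ is locally
constant.

Ergodicity only means that no eigenvalue of $A$ is a root of unity. Already on $\TT^4$ there are ergodic
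automorphisms whose \emph{center} $E^c$, the sum of the generalized eigenspaces for eigenvalues of modulus
one, is non-trivial. These are not structurally stable. Hirsch, Pugh, Shub~\cite{HPS77} asked whether they
remain ergodic under volume preserving perturbations. For $\dim E^c=2$ this was proved by
Rodriguez Hertz~\cite{RH05}, in a $C^r$ topology with $r$ large and under an irreducibility assumption that
Argentieri, Ulliana~\cite{AU} have recently removed. Avila, Viana~\cite{AV10} obtained the Bernoulli
property for symplectic perturbations on $\TT^4$.

Here we study the corresponding problem for Berg's theorem: \emph{does intrinsic ergodicity persist under
perturbation?} Several non-hyperbolic systems are known to have a unique measure of maximal entropy.
See Newhouse, Young~\cite{NY83}, Buzzi, Fisher, Sambarino, V\'asquez~\cite{BFSV12}, Ures~\cite{Ure12} and
Buzzi, Fisher~\cite{BF13}. Those results use a semiconjugacy to a hyperbolic automorphism, which is not
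available here. The finiteness theorem of Mongez, Pacifico, Poletti~\cite{MPP} requires a dominated
splitting of the center, whereas $A$ rotates its center. Uniqueness can also fail robustly when the center
leaves are circles, by Rodriguez Hertz, Rodriguez Hertz, Tahzibi, Ures~\cite{RRTU12}.

The closest earlier result is due to Hua, Saghin, Xia~\cite{HSX08}. They proved that $h(f)\ge h(A)$ near
$A$. For $\dim E^c=2$, they also showed that the entropy is continuous in the $C^\infty$ topology, and that
ergodic measures with entropy larger than $h(A)$ are hyperbolic. This does not decide when $h(f)>h(A)$, nor
how many measures of maximal entropy there are. As far as we know, the problem above was open for every
non-hyperbolic ergodic automorphism.

\begin{main}\label{main.unique}
Let $A$ be an ergodic automorphism of $\TT^d$ with $\dim E^c=2$. There are $r<\infty$ and a
$C^r$-neighborhood $\cU$ of $A$ such that every $f\in\cU$ has at most one measure of maximal entropy, and
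exactly one if $f$ is $C^\infty$. This measure is Bernoulli.
\end{main}

The perturbations need not preserve volume. Together with the hyperbolic case, the theorem covers all
ergodic automorphisms in dimension $d\le5$.

Our second result has no restriction on the center. We call $A$ \emph{irreducible} if its characteristic
polynomial is irreducible over $\QQ$. We call it \emph{entropy rigid} if, for some $r<\infty$, every $f$
that is $C^r$-close to $A$ and satisfies $h(f)=h(A)$ is topologically conjugate to $A$.

\begin{main}\label{main.rigid}
An ergodic automorphism of $\TT^d$ is entropy rigid if and only if it is hyperbolic or irreducible.
\end{main}

The value of $r$ that we obtain is large and depends on $A$. We make no claim about $C^1$-neighborhoods,
nor about uniqueness when $\dim E^c>2$.

The proofs study the random walk that moves a point at random along its strong-unstable leaf and then
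applies $f$. The law of the move is Lebesgue measure on the unstable space of $A$, pulled back by a map of
the type introduced by Franks~\cite{Fra70}. For maps that factor over Anosov, these pull-backs are the
reference measures of Ures, Viana, Yang, Yang~\cite{UVYY}. We change coordinates along the center so that
the walk has almost no drift. If what remains of the perturbation is much smaller than before, we repeat.
If the process never stops, it converges to a conjugacy. If it stops, center vectors evolve almost as
martingales whose direction fluctuates. Their expected length then grows exponentially, and this creates
entropy. When $\dim E^c=2$, a central limit theorem shows that center arcs can be stretched without being
bent, and this produces homoclinic intersections.

An iteration that either converges or yields exponential behavior goes back to Dolgopyat,
Krikorian~\cite{DK07}, who treated Lyapunov exponents of random perturbations of rotations. Convexity
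arguments for the mean stretching of curves are classical in turbulence, see Cocke~\cite{Coc69}.
Obata~\cite{Oba21} used invariant manifolds of definite size to prove intrinsic ergodicity of the standard
map. Like him, we conclude with a criterion of Buzzi, Crovisier, Sarig~\cite{BCS22}.

Section~\ref{s.definitions} states two more detailed results, Theorems~\ref{main.dichotomy}
and~\ref{main.homoclinic}. Section~\ref{s.walk} introduces the random walk and carries out the iteration.
Those two theorems are proved in Sections~\ref{s.dichotomy} and~\ref{s.homoclinic}, and
Theorem~\ref{main.unique} is deduced in Section~\ref{s.unique}. Section~\ref{s.examples} gives the examples
that complete Theorem~\ref{main.rigid}. Two regularity statements are proved in the appendix.

\section{Definitions and statements}\label{s.definitions}

\subsection{The automorphism}

Let $\RR^d=E^u\oplus E^c\oplus E^s$ be the splitting of $A$ into unstable, center and stable spaces, and
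write $x=x^u+x^c+x^s$. Recall that $h(A)=\log|\det A|_{E^u}|$. Until Section~\ref{s.examples} we assume:
\begin{enumerate}
\item[(H)] $A$ is ergodic, and exactly one irreducible factor of its characteristic polynomial, counted
with multiplicity, has a root of modulus one.
\end{enumerate}
This holds if $A$ is ergodic and $\dim E^c=2$. It also holds if $A$ is ergodic, irreducible and not
hyperbolic.

Under (H) there is a rational invariant splitting $\RR^d=W\oplus W'$ such that $E^c\subset W$, the
restriction $A|_W$ is irreducible, and $A|_{W'}$ is hyperbolic. If $A$ is irreducible then $W=\RR^d$.
The eigenvalues on $E^c$ are simple, and $E^u\cap W\neq0$ by Kronecker's theorem. We fix a Euclidean norm
for which $E^u\cap W$, $E^u\cap W'$, $E^c$ and $E^s$ are orthogonal, $A|_{E^c}$ is an isometry, and
$A^{-1}|_{E^u}$ and $A|_{E^s}$ have norm at most $\lambda<1$. Affine subspaces parallel to $E^c$, and their
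images in $\TT^d$, are called \emph{leaves}.

\begin{main}\label{main.dichotomy}
Assume \textup{(H)}. There are $r<\infty$ and a $C^r$-neighborhood $\cU$ of $A$ such that every $f\in\cU$
satisfies one of the following:
\begin{enumerate}
\item[(a)] $h(f)=h(A)$, and $f$ is topologically conjugate to a map $x\mapsto Ax+v(x)$, where
$v:\TT^d\to E^c$ is continuous and invariant under translations by $W$;
\item[(b)] $h(f)>h(A)$.
\end{enumerate}
\end{main}

The conjugacy that we construct in case (a) sends center leaves of $f$ to leaves. So in that case $f$ has
no hyperbolic periodic point. In particular, (b) holds on an open and dense subset of $\cU$.

\subsection{Homoclinic relations}

Two hyperbolic periodic points are \emph{homoclinically related} if the unstable manifold of each has a
transverse intersection with the stable manifold of the other.

\begin{main}\label{main.homoclinic}
If $\dim E^c=2$, then $r$ and $\cU$ may be chosen so that, in case \textup{(b)}, any two hyperbolic
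periodic points of $f$ with unstable dimension $\dim E^u+1$ are homoclinically related.
\end{main}

\subsection{Norms and constants}

Functions on $\TT^d$ are viewed as periodic functions on $\RR^d$, and maps are identified with their lifts.
From now on \emph{$D$ denotes the derivative along leaves}. We write $|\psi|_j=\sup|D^j\psi|$, and
$[\psi]_\gamma$ for the $\gamma$-H\"older seminorm in all variables. Let
$$
\osc\psi=\sup\{|\psi(x)-\psi(y)|: x-y\in W\},
$$
and let $\Pi\psi$ be the average of $\psi$ over the cosets of the subtorus $W/(W\cap\ZZ^d)$. The
Landau--Kolmogorov inequality on each leaf gives
\begin{equation}\label{eq.interpolation}
|\psi|_j\le C|\psi|_i^{(l-j)/(l-i)}|\psi|_l^{(j-i)/(l-i)}\qquad\text{for } 0\le i<j<l.
\end{equation}
Here $|\psi|_0$ may be replaced by $\osc\psi$.

A H\"older exponent $\alpha\in(0,1)$ and exponents $M_0,\dots,M_4$ will appear. They depend only on $A$.
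We then take an integer $L\ge200$, large in terms of these, and set $r=L+1$. The letters $C,c$ denote
positive constants that depend only on $A$ and $L$. The parameter $\eta>0$ is always assumed small in
terms of all these, and we put
$$
\tau=\lceil(\log\eta)^2\rceil .
$$
So $\tau$ is smaller than any fixed negative power of $\eta$, and $e^{-c\tau}$ is smaller than any fixed
positive power.

\section{The random walk}\label{s.walk}

\subsection{$u$-systems}

A \emph{$u$-system} consists of a homeomorphism $F$ of $\TT^d$ and a continuous action $(U_t)_{t\in E^u}$
of the group $E^u$ on $\TT^d$, such that
$$
F(x)=Ax+v(x),\qquad U_t(x)=x+t+\beta_t(x),\qquad F\circ U_t=U_{At}\circ F .
$$
The functions $v$ and $\beta_t$ are required to take values in $E^c$ and to be $C^L$ along leaves. Write
$$
g_t(x)=F(U_t(x))=A(x+t)+w_t(x),\qquad\text{so that}\quad w_t=A\beta_t+w_0\circ U_t .
$$
Decompose $t=t'+t''$ with $t'\in E^u\cap W$ and $t''\in E^u\cap W'$. Let $B$ be the set where $|t'|\le1$ and
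$|t''|\le1$. We measure a $u$-system by the two numbers
$$
\omega=\sup_{t\in B}\osc w_t\qquad\text{and}\qquad K=\sup_{t\in B}|w_t|_L+[w]_\alpha ,
$$
where the H\"older seminorm is taken jointly in $(t,x)\in B\times\TT^d$. The next statement is proved in
the appendix.

\begin{proposition}\label{p.model}
There is $\alpha\in(0,1)$, independent of $L$, with the following property. If $f$ is $C^{L+1}$-close to
$A$, there is a homeomorphism $H$ of $\TT^d$ that maps each center leaf of $f$ onto a leaf by a $C^L$
diffeomorphism, and such that $F=HfH^{-1}$ is part of a $u$-system with $K\le C$. Moreover, $\omega$ and
$\sup_{t\in B}|\beta_t|_1$ tend to zero as $f\to A$. The same $H$ serves for $f^{-1}$ and $A^{-1}$.
\end{proposition}

Let $t_1,t_2,\dots$ be independent and uniformly distributed in $B$, and let $\cF_j$ be the
$\sigma$-algebra generated by $t_1,\dots,t_j$. Given a starting point $x$, put $x_j=g^j(x)$, where
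\begin{equation}\label{eq.composition}
g^j=g_{t_j}\circ\dots\circ g_{t_1}=F^j\circ U_{s_j},\qquad s_j=\sum_{i=1}^jA^{1-i}t_i .
\end{equation}
The \emph{drift} $\EE w$ is the average of $w_t$ over $t\in B$. We call a $u$-system
\begin{itemize}
\item \emph{$\eta$-small} if $\omega\le\eta$ and $K\le\eta^{-1}$;
\item \emph{$\eta$-balanced} if $\eta^2\le\omega\le\eta^{9/10}$, $K\le\eta^{-2}$ and
$\osc(\EE w)\le\eta^{L/3}$.
\end{itemize}
In both cases, \eqref{eq.interpolation} applied to $w_t$ and to differences of translates gives
\begin{equation}\label{eq.low}
|w_t|_j\le\eta^{4/5}\quad\text{and}\quad[D^jw]_{\alpha/2}\le C\eta^{-2}\qquad\text{for }1\le j\le4 .
\end{equation}
In the balanced case it also gives
\begin{equation}\label{eq.drift}
|\EE w|_j\le\eta^{L/4}\qquad\text{for }1\le j\le4 .
\end{equation}

\subsection{Equidistribution}

We compare $g_t$ with the map
$$
g^\circ_t(x)=A(x+t)+\Pi w_{t''}(x),
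$$
which satisfies $g_t^\circ(x+e)=g_t^\circ(x)+Ae$ for $e\in W$. The \emph{reference walk} starting at $x$ is
$Y_j=g^\circ_{t_j}\circ\dots\circ g^\circ_{t_1}(x)$.

\begin{lemma}\label{l.compare}
We have $x_j-Y_j\in E^c$ and $|x_j-Y_j|\le Cj\omega$.
\end{lemma}

\begin{proof}
Let $m$ be the supremum of $|\beta_s|_0$ over $s\in E^u\cap W$ with $|s|\le1$. For such $s$, the map $U_s$
preserves each coset of $W$, and $\osc\beta_s\le2\omega$. The identities
$$
\beta_{As}\circ F=A\beta_s+w_0\circ U_s-w_0\qquad\text{and}\qquad\beta_{2s}=\beta_s+\beta_s\circ U_s
$$
give $|\beta_{As}|_0\le|\beta_s|_0+\omega$ and $|\beta_s|_0\le\frac12|\beta_{2s}|_0+\omega$. Choose $p$ with
$\lambda^p\le1/2$. Then $|\beta_s|_0\le|\beta_{A^{-p}s}|_0+p\omega\le m/2+(p+1)\omega$, and so
$m\le C\omega$.

Since $w_t=A\beta_{t'}+w_{t''}\circ U_{t'}$, it follows that $|g_t-g_t^\circ|_0\le C\omega$ for $t\in B$.
Finally,
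$$
x_{j+1}-Y_{j+1}=(g_{t_{j+1}}-g^\circ_{t_{j+1}})(x_j)+A(x_j-Y_j),
$$
and $A$ is an isometry of $E^c$.
\end{proof}

\begin{lemma}\label{l.equidistribution}
For any $u$-system, any starting point and any function $\psi$,
$$
\Big|\EE\psi(Y_n)-\int\psi\,dx\Big|\le Ce^{-cn}[\psi]_{\alpha/2}.
$$
\end{lemma}

\begin{proof}
By Katznelson~\cite[Lemma~3]{Ktz71}, the restriction to $E^u$ of a non-zero integer linear form $k$ has
norm at least $c|k|^{-d}$. The indicator function of $B$ has bounded variation, so
$|\EE e^{2\pi ik(A^nt_1)}|\le C\lambda^n|k|^d$. Approximate $\psi$ by its Fej\'er mean of order $N$. For every
$y$ we get
$$
\Big|\EE\psi(y+A^nt_1)-\int\psi\,dx\Big|\le C\big(N^{-\alpha/2}+\lambda^nN^{2d}\big)[\psi]_{\alpha/2},
$$
which is at most $Ce^{-cn}[\psi]_{\alpha/2}$ for a suitable $N$. Applied to $A|_W$, the same argument gives
the same bound for $|\EE\psi(y+A^nt_1')-\Pi\psi(y)|$.

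Now $Y_n-A^nt_1'$ is independent of $t_1'$. By the second estimate, we may replace $\EE\psi(Y_n)$ with
$\EE\,\Pi\psi(Y_n)=\EE\,\Pi\psi(A^nx+A^ns_n)$. Then we apply the first estimate to $\Pi\psi$.
\end{proof}

Testing against a bump function, we obtain for any fixed $M$, any $y$ and any $n\ge\tau$ that
\begin{equation}\label{eq.hit}
\PP\big(\operatorname{dist}(Y_n,y)\le\eta^M\big)\ge c\,\eta^{dM}.
\end{equation}

\subsection{Removing the drift}

\begin{proposition}\label{p.step}
Given an $\eta$-small system, there is $\phi:\TT^d\to E^c$ with
\begin{equation}\label{eq.phi}
|\phi|_0\le C\tau\eta,\qquad|\phi|_1\le\eta^{3/4},\qquad|\phi|_L+[\phi]_\alpha\le C\tau^2\eta^{-1}
\end{equation}
such that the conjugate of the system by $\Phi=\id+\phi$ is $\eta^2$-small or $\eta$-balanced.
\end{proposition}

\begin{proof}
Let $P\psi=\EE(\psi\circ g_{t_1})$. Put $\psi_0=\EE w-\Pi\EE w$, $\psi_j=P^j\psi_0$ and $n=L\tau$. We claim
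that, for $j\le n$,
\begin{equation}\label{eq.psi}
|\psi_j|_0\le\eta,\quad|\psi_j|_1\le4\eta^{4/5},\quad|\psi_j|_L\le C\tau\eta^{-1},\quad
[\psi_j]_\alpha\le C\eta^{-1}.
\end{equation}
The first bound is clear. The next two follow from \eqref{eq.low} and Lemma~\ref{l.composition}. For the
last one we may take $j\ge1$, and it suffices to estimate $\psi_j(x+e)-\psi_j(x)$ for $|e|\le1$ in each of
$E^c$, $E^s$ and $E^u$. The bound on $|\psi_j|_1$ takes care of $E^c$.

Let $e\in E^s$. Then $g^i(x+e)=x_i+A^ie+z_i$, where $z_i\in E^c$, $z_0=0$ and
$$
|z_{i+1}|\le(1+\eta^{4/5})|z_i|+K\lambda^{\alpha i}|e|^\alpha .
$$
So $|z_j|\le CK|e|^\alpha$, and $|\psi_0(g^j(x+e))-\psi_0(x_j)|\le CK|e|^\alpha$. Now take expectations.

Let $e\in E^u$. Since $g_t\circ U_e=g_{t+e}$, and the symmetric difference of $B$ and $B+e$ has volume at
most $C|e|$, we have $|\psi_j(U_e(x))-\psi_j(x)|\le C|e|$. The identity
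$A\beta_e(x)=w_e(x)-w_0(x+e+\beta_e(x))$ gives
\begin{equation}\label{eq.beta}
|\beta_e|_0\le CK|e|^\alpha .
\end{equation}
So we may replace $U_e(x)$ by $x+e$ at the cost of $CK|e|^\alpha$. This proves \eqref{eq.psi}.

Next, $\psi_{j+\tau}(x)=\EE\psi_j(x_\tau)$. By Lemmas~\ref{l.compare} and~\ref{l.equidistribution}, this
differs from the constant $\int\psi_j\,dx$ by at most $C\tau\eta|\psi_j|_1+\eta^L$. By
\eqref{eq.interpolation},
$$
|\psi_j|_1\le C\big(\eta^{-1/2}\osc\psi_j+\eta^{(L-1)/2}|\psi_j|_L\big).
$$
Therefore $\osc\psi_{j+\tau}\le\eta^{2/5}\osc\psi_j+\eta^{2L/5}$. After $L$ such steps,
$\osc\psi_n\le\eta^{L/3}$.

Define $\phi=\sum_{j<n}A^{-j-1}\psi_j$. Then \eqref{eq.phi} follows from \eqref{eq.psi}. The conjugate system
$(\Phi F\Phi^{-1},\Phi U_t\Phi^{-1})$ has
$$
\tilde w_t=(w_t+\phi\circ g_t-A\phi)\circ\Phi^{-1}.
$$
Hence $\tilde\omega\le C\tau\eta\le\eta^{9/10}$, and Lemma~\ref{l.composition} gives
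$\tilde K\le C\tau^2\eta^{-1}\le\eta^{-2}$. The new drift telescopes:
$$
(\EE\tilde w)\circ\Phi=\EE w+P\phi-A\phi=\Pi\EE w+A^{-n}\psi_n .
$$
So $\osc(\EE\tilde w)\le\eta^{L/3}$. The new system is $\eta^2$-small if $\tilde\omega\le\eta^2$, and
$\eta$-balanced otherwise.
\end{proof}

\begin{corollary}\label{c.iteration}
Given an $\eta_0$-small system with $\eta_0$ small enough, there is a homeomorphism $\Psi$ preserving each
leaf such that one of the following holds:
\begin{enumerate}
\item $\Psi F\Psi^{-1}=A+v$, where $v:\TT^d\to E^c$ is continuous and $\osc v=0$;
\item the conjugate system is $\eta$-balanced for some $\eta\le\eta_0$, the map $\Psi$ is a $C^L$
diffeomorphism on each leaf, $|D\Psi^{\pm1}-I|\le\eta_0^{1/2}$, and $[\Psi^{-1}-\id]_\alpha\le\eta^{-2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p.step} with $\eta=\eta_0,\eta_0^2,\eta_0^4,\dots$ until a balanced system appears.
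Let $\Psi_i=\Phi_i\circ\dots\circ\Phi_0$ be the successive conjugacies. By \eqref{eq.phi} we have
$|D\Psi_i^{\pm1}-I|\le\eta_0^{1/2}$. If the process stops, then (2) follows from \eqref{eq.phi} and
Lemma~\ref{l.composition}.

Otherwise $\Psi_i$ converges uniformly to a map $\Psi$ that is a bi-Lipschitz bijection of each leaf, and
hence a homeomorphism. The functions $\Psi_i\circ F-A\Psi_i$ take values in $E^c$ and their oscillations tend
to zero. So $v=\Psi\circ F-A\Psi$ has $\osc v=0$. Then $v=v\circ\Psi$, and (1) holds.
\end{proof}

\section{Proof of Theorem~\ref{main.dichotomy}}\label{s.dichotomy}

Fix an $\eta$-balanced system. Our goal is to show that $h(F)>h(A)$.

\subsection{Center vectors change direction}

Let $e\in E^c\otimes\CC$ be an eigenvector of $A$ with eigenvalue $\theta$, normalized so that its entries are
algebraic integers in $\QQ(\theta)$. The Galois conjugates of $e$ span $W\otimes\CC$. So, if an integer linear
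form $k$ does not vanish on $W$, then $k(e)$ is a non-zero algebraic integer. Taking its norm gives
\begin{equation}\label{eq.liouville}
|k(e)|\ge c|k|^{-d}.
\end{equation}

\begin{lemma}\label{l.fourier}
There are $t_*\in B$ and an integer linear form $k$, not vanishing on $W$, such that $|k|\le\eta^{-M_0}$ and
the Fourier coefficient $\widehat w_{t_*}(k)$ has norm at least $\eta^{M_0}$.
\end{lemma}

\begin{proof}
For some $t_*$, the function $w_{t_*}-\Pi w_{t_*}$ has supremum norm at least $\eta^2/2$. Its $\alpha$-H\"older
seminorm is at most $2\eta^{-2}$, so its Fej\'er mean of order $N=\lceil\eta^{-5/\alpha}\rceil$ approximates it
within $C\eta^3$. Hence one of the coefficients involved has norm at least $c\eta^2N^{-d}$.
\end{proof}

For a unit vector $\xi\in E^c$ define
$$
Q(t,x,\xi)=A\xi\wedge Dw_t(x)\xi .
$$
Its norm is the length of the component of $Dg_t(x)\xi$ orthogonal to $A\xi$.

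\begin{lemma}\label{l.turn}
There are $J$ and $M_1$, depending only on $A$, such that for every unit vector $\xi\in E^c$ some
$0\le i\le J$ satisfies $\sup_x|Q(t_*,x,A^i\xi)|\ge\eta^{M_1}$.
\end{lemma}

\begin{proof}
The $k$-th Fourier coefficient of $Q(t_*,\cdot,A^i\xi)$ has norm
\begin{equation}\label{eq.coefficient}
2\pi\,|k(A^i\xi)|\,|A^{i+1}\xi\wedge\widehat w_{t_*}(k)| .
\end{equation}
Write $k(A^i\xi)=\sum_la_l\theta_l^i$, where the $\theta_l$ are the eigenvalues on $E^c$. By
\eqref{eq.liouville}, $a=\max|a_l|$ is at least $c|k|^{-d}$. The Vandermonde matrix of the $\theta_l$ is
invertible, so $|k(A^i\xi)|\ge c_0a$ for some $i<d$, with $c_0$ depending only on $A$. Fix $q\ge1$ such that
$\sum_l|\theta_l^q-1|\le c_0/2$. Then also $|k(A^{i+q}\xi)|\ge c_0a/2$.

By ergodicity, $A^q$ has no real eigenvector in $E^c$. So the lines through $A^{i+1}\xi$ and $A^{i+q+1}\xi$
make an angle bounded from below. For one of the indices $i$ and $i+q$, the last factor in
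\eqref{eq.coefficient} is then at least $c|\widehat w_{t_*}(k)|$. Take $J=d+q$ and $M_1=(d+1)M_0+1$.
\end{proof}

\subsection{Expansion in the mean}

\begin{proposition}\label{p.expansion}
There is $N\ge1$ such that $\EE|Dg^N(x)\xi|\ge7|\xi|$ for all $x\in\TT^d$ and $\xi\in E^c$.
\end{proposition}

\begin{proof}
Let $|\xi|=1$ and $n=\tau+J+1$. Put
$$
\xi_l=Dg^l(x)\xi,\qquad\zeta_l=\xi_l/|\xi_l|,\qquad Q_l=|Q(t_{l+1},x_l,\zeta_l)| .
$$
By \eqref{eq.low}, $1/2\le|\xi_l|\le2$ for $l\le n$. For a unit vector $a$ and a small vector $b$ we have
$|a+b|\ge1+\langle a,b\rangle+|a\wedge b|^2/4$. Apply this with $a=A\zeta_l$ and $b=Dw_{t_{l+1}}(x_l)\zeta_l$.
The conditional expectation of the linear term is controlled by \eqref{eq.drift}. Summing over $l$,
\begin{equation}\label{eq.jensen}
\EE|\xi_n|\ge1-2n\eta^{L/4}+\frac18\,\EE\sum_{l<n}Q_l^2 .
\end{equation}

Apply Lemma~\ref{l.turn} to $A^\tau\xi$. We find $\tau\le j<n$ such that $q=Q(t_*,\cdot,A^j\xi)$ has
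$S=|q|_0\ge\eta^{M_1}$. Let the maximum be attained at $x_*$. Since $|q|_{L-1}\le C\eta^{-2}$, inequality
\eqref{eq.interpolation} gives $|q|_1\le\eta^{-1/2}S$, provided that $L\ge3M_1+10$.

Let $M_2=2(M_1+3)/\alpha$. Consider the event that $t_{j+1}$ and $Y_j$ are within $\eta^{M_2}$ of $t_*$ and
$x_*$, respectively. By \eqref{eq.hit} and independence, it has probability at least $c\eta^{2dM_2}$.
By Lemma~\ref{l.compare}, $x_j=Y_j+z$ with $z\in E^c$ and $|z|\le\eta^{4/5}$. On this event, \eqref{eq.low}
gives
$$
|Q(t_{j+1},x_j,A^j\xi)|\ge|q(x_*+z)|-C\eta^{M_1+1}\ge S/2 .
$$
The function $Q$ is $1$-Lipschitz in its last variable, and $|\zeta_{l+1}-A\zeta_l|\le2Q_l$. So
$Q_j\ge S/2-2\sum_{l<j}Q_l$. Consequently $\sum_{l<n}Q_l\ge S/4$ and $\sum_{l<n}Q_l^2\ge S^2/(16n)$.

The last term in \eqref{eq.jensen} is therefore at least $2\eta^{M_3}$, where $M_3=2M_1+2dM_2+1$. Provided that
$L\ge4M_3+4$, we get $\EE|\xi_n|\ge1+\eta^{M_3}$, uniformly in $x$ and $\xi$. By the Markov property, a large
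multiple $N$ of $n$ has the required property.
\end{proof}

\subsection{Counting orbits}

\begin{proposition}\label{p.entropy}
Every $\eta$-balanced system has $h(F)\ge h(A)+(\log2)/N$.
\end{proposition}

\begin{proof}
We work in $\RR^d$. The maps $g^N$ are uniformly $C^2$ along leaves. So there is $\delta_0>0$ such that
$\EE|g^N(x)-g^N(y)|\ge6|x-y|$ whenever $x,y$ lie in one leaf and $|x-y|\le\delta_0$. Thus
$$
\EE\diam g^N(\gamma)\ge6\diam\gamma
$$
for every arc $\gamma$ in a leaf with $\diam\gamma\le\delta_0$.

Let $Z_m(\gamma)$ be the largest number of points of $\gamma$ any two of which are sent at least $\delta_0$
apart by one of $g^N,g^{2N},\dots,g^{mN}$. We claim that
\begin{equation}\label{eq.branching}
\EE Z_m(\gamma)\ge2^m\diam\gamma/\delta_0 .
\end{equation}
This is clear for $m=0$. Any arc of diameter $\ell$ contains subarcs of diameter at most $\delta_0$, at mutual
distance at least $\delta_0$, whose diameters add up to at least $\ell/3$. Indeed, if $\ell>\delta_0$, cut the
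leaf into slabs of width $\delta_0$ orthogonal to a diameter of the arc, and take a subarc of diameter
$\delta_0$ in every second slab that the arc crosses. Apply this to $g^N(\gamma)$ and condition on $\cF_N$.
Then \eqref{eq.branching} follows by induction.

Fix $\gamma$ of diameter $\delta_0$ and let $n=mN$. With $R=2/(1-\lambda)$, formula \eqref{eq.composition}
gives
$$
F^j\circ U_{s_n}=U_{A^j(s_n-s_j)}\circ g^j\quad\text{and}\quad|A^j(s_n-s_j)|\le R
\qquad\text{for }0\le j\le n .
$$
The maps $U_s$ with $|s|\le R$ are equicontinuous. So there is $\delta_1\in(0,1)$ such that $U_{s_n}$ sends
the points counted by $Z_m(\gamma)$ to an $(n+1,\delta_1)$-separated set for $F$. Let $\Sigma(s)$ be the largest
cardinality of such a separated set in $U_s(\gamma)$. The density of $s_n$ is bounded by the supremum of the
density of $t_1$. Hence
$$
\int_{|s|\le R}\Sigma(s)\,ds\ge c\,2^m .
$$

Let $\Gamma$ be a unit cubic lattice in $E^u$. Since $A^{-n}\Gamma$ has covolume $e^{-nh(A)}$, some coset of it
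satisfies $\sum\Sigma(s)\ge c\,2^me^{nh(A)}$, where the sum is over its elements with $|s|\le R$. For distinct
$s$ in this coset, the arcs $F^n(U_s(\gamma))$ are at least $1$ apart in the $E^u$ coordinate. We have found
$c\,2^me^{nh(A)}$ separated points in a compact set independent of $n$. The entropy of $F$ may be computed on
compact subsets of the covering space~\cite[Theorem~8.12]{Wal82}, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.dichotomy}]
Fix a small $\eta_0$. Choose $\cU$ so that the system given by Proposition~\ref{p.model} is $\eta_0$-small, and
apply Corollary~\ref{c.iteration}. In case (2), Proposition~\ref{p.entropy} gives (b).

In case (1), the map $A+v$ is equivariant under translations by $W$, with twist $A|_W$. It induces the same
automorphism as $A$ on the quotient torus. By Bowen~\cite[Theorem~19]{Bow71}, the entropy of such a map is the
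sum of the entropies of the twist and of the quotient map. This sum is $h(A)$, and so (a) holds.
\end{proof}

\section{Proof of Theorem~\ref{main.homoclinic}}\label{s.homoclinic}

Now $\dim E^c=2$. Identify $E^c$ with $\CC$, so that $A$ acts as multiplication by a number $\theta$ of modulus
one. In the first two subsections the system is $\eta$-balanced. We put $\rho=\eta^{1/2}$.

\subsection{Second moments}

Write $Dw_t(x)\xi=a_t(x)\xi+b_t(x)\bar\xi$. Let $\|\cdot\|$ be the $L^2$ norm on $B\times\TT^d$ for normalized
Lebesgue measure. The symbols of $\partial$ and $\bar\partial$ have the same modulus, so by Parseval's identity
we may define
$$
\sigma=\|a\|=\|b\| .
$$
Lemma~\ref{l.fourier}, inequality \eqref{eq.liouville} and H\"older continuity in $t$ give
$\sigma\ge\eta^{M_4}$. By \eqref{eq.low}, $\sigma\le\eta^{4/5}$. We require $L\ge10M_4+21$. Then Parseval's
identity and H\"older's inequality yield
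$$
\|D^iw\|\le C\sigma(\eta^{-2}/\sigma)^{(i-1)/(L-1)}\le C\sigma/\rho\qquad\text{for }2\le i\le6 .
$$
Define
$$
V_t(x)=|Dw_t(x)|+\rho\max_{2\le i\le4}\ \sup_{z\in E^c,\,|z|\le1}|D^iw_t(x+z)| .
$$
The Sobolev embedding $H^2\subset C^0$ on the unit disk gives $\|V\|\le C\sigma$. By \eqref{eq.low}, we also
have $V\le2\eta^{4/5}$ and $[V]_{\alpha/2}\le C\eta^{-2}$.

We shall follow the walk for a long time, so we restart the reference walk at each step. For $j\ge\tau$ let
$$
y_j=g^\circ_{t_j}\circ\dots\circ g^\circ_{t_{j-\tau+1}}(x_{j-\tau}),
$$
and for $j<\tau$ let $y_j=x_j$. Put $V_j=V_{t_{j+1}}(y_j)$. Lemma~\ref{l.compare} gives
$|x_j-y_j|\le\eta^{4/5}$, and so
\begin{equation}\label{eq.dominate}
\rho^{i-1}|D^iw_{t_{j+1}}(x_j+z)|\le3V_j\qquad\text{for }|z|\le2\rho\text{ and }1\le i\le4 .
\end{equation}
Lemma~\ref{l.equidistribution} gives
\begin{equation}\label{eq.moment}
\EE(V_j^2\mid\cF_{j-\tau})\le C\sigma^2\qquad\text{for }j\ge\tau .
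\end{equation}

\subsection{Stretching without bending}

\begin{proposition}\label{p.block}
Let $\delta>0$ be small enough, and let $\eta$ be small in terms of $\delta$. For every $x$ and every unit
vector $\xi\in E^c$, some finite composition $g$ of maps $g_t$ satisfies $|Dg(x)|\le2$,
$$
|Dg(x)\xi|\ge1+2\delta,\qquad|Dg(x)(i\xi)|\le1-2\delta,\qquad\sup_{|z|\le\rho}|D^2g(x+z)|\le1/\rho .
$$
\end{proposition}

\begin{proof}
We show that $g^n$, with $n=\lceil\delta^2/\sigma^2\rceil$, has these properties with positive probability.
The constants $C$ below do not depend on $\delta$. As $\eta\to0$, we have $n\sigma^2\to\delta^2$ and
$n\eta^{L/4}\to0$. By \eqref{eq.moment},
\begin{equation}\label{eq.total}
\EE\sum_{j<n}V_j^2\le Cn\sigma^2+4\tau\eta^{8/5}\le C\delta^2 .
\end{equation}

\smallskip
\noindent\emph{Step 1: the nonlinear terms.}
On the unit disk define $G_j(z)=\rho^{-1}A^{-j}(g^j(x+\rho z)-x_j)$. Then $G_0=\id$ and
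$G_{j+1}=G_j+\chi_j\circ G_j$, where
$$
\chi_j(z)=\rho^{-1}A^{-j-1}\big(w_{t_{j+1}}(x_j+\rho A^jz)-w_{t_{j+1}}(x_j)\big).
$$
We have $\chi_j(0)=0$. On $|z|\le2$, the derivatives of $\chi_j$ of orders $1$ to $4$ are bounded by $3V_j$, by
\eqref{eq.dominate}. Those of $\EE(\chi_j\mid\cF_j)$ are bounded by $\eta^{L/4}$, by \eqref{eq.drift}.

Let $T$ be the first $j$ for which $\|G_j-\id\|_{H^4}>\delta^{2/3}$. For $j<T$ the map $G_j$ is $C^2$-close to
the identity, since $H^4\subset C^2$. In the chain rule up to order $4$, each term contains at most one
derivative of $G_j$ of order greater than $2$. Hence, for $j<T$,
$$
\|\chi_j\circ G_j\|_{H^4}\le CV_j\qquad\text{and}\qquad
\|\EE(\chi_j\circ G_j\mid\cF_j)\|_{H^4}\le C\eta^{L/4}.
$$
Martingale differences in a Hilbert space are orthogonal. With \eqref{eq.total}, this gives
$\EE\|G_{\min(n,T)}-\id\|_{H^4}^2\le C\delta^2$. Therefore $\PP(T\le n)\le C\delta^{2/3}$.

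Put $\Delta_j=D\chi_j(0)$ and $R=\sum_{j<\min(n,T)}\Delta_j(DG_j(0)-I)$. The same argument gives
$\EE|R|^2\le C\delta^{4/3}\delta^2$. So, outside an event of probability at most $C\delta^{2/3}$,
\begin{equation}\label{eq.good}
\|G_n-\id\|_{C^2}\le C\delta^{2/3}\qquad\text{and}\qquad\Big|DG_n(0)-I-\sum_{j<n}\Delta_j\Big|\le\delta/2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the linear term.}
Let $a_j=a_{t_{j+1}}(x_j)$ and $b_j=b_{t_{j+1}}(x_j)$. Then
$\Delta_j\zeta=\theta^{-1}a_j\zeta+\theta^{-2j-1}b_j\bar\zeta$. Hence
$$
\sum_{j<n}\langle\Delta_j\xi,\xi\rangle=S_1+S_2\qquad\text{and}\qquad
\sum_{j<n}\langle\Delta_j(i\xi),i\xi\rangle=S_1-S_2,
$$
where
$$
S_1=\sum_{j<n}\Re(\theta^{-1}a_j),\qquad S_2=\sum_{j<n}\Re(\theta^{-2j-1}\bar\xi^2b_j).
$$
We claim that there is an absolute constant $p_0>0$ such that, for $\eta$ small,
\begin{equation}\label{eq.quadrant}
\PP(|S_1|<\delta\text{ and }S_2>4\delta)\ge p_0 .
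\end{equation}
It suffices to prove this along a subsequence of any given sequence of systems, points and vectors with
$\eta\to0$, keeping $\delta$ fixed.

The increments of $(S_1,S_2)$ tend to zero uniformly. So does the sum of the norms of their conditional means.
Each entry of the matrix of conditional second moments of the $j$-th increment has the form $q_j(x_j)$. Here
$q_j(y)$ is the average over $t$ of a quadratic form in $Dw_t(y)$ with bounded deterministic coefficients.
We check that
\begin{equation}\label{eq.lln}
\sum_{j<n}\Big(q_j(x_j)-\int q_j\,dx\Big)\longrightarrow0\quad\text{in probability.}
\end{equation}
The terms with $j<\tau$ contribute at most $C\tau\eta^{8/5}$. Since
$|Dw_t(x_j)-Dw_t(y_j)|\le\eta^{3/10}V_t(y_j)$, estimate \eqref{eq.total} allows us to replace $x_j$ by $y_j$.
By Lemma~\ref{l.equidistribution}, we may replace $\int q_j\,dx$ by $\EE(q_j(y_j)\mid\cF_{j-\tau})$. The
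resulting summands are orthogonal when their indices differ by at least $\tau$. Each has second moment at most
$C\eta^{8/5}\sigma^2$, by \eqref{eq.moment}. So the sum has second moment at most $Cn\tau\eta^{8/5}\sigma^2$,
which tends to zero. This proves \eqref{eq.lln}.

The sums $\sum_{j<n}\theta^{2j}$ and $\sum_{j<n}\theta^{4j}$ are bounded, and
$2(\Re z)^2=|z|^2+\Re z^2$. Thus $\sum_j\int q_j\,dx$ is at most $n\sigma^2$ for the entry $(1,1)$, is
$O(\sigma^2)$ for the entry $(1,2)$, and is $n\sigma^2/2+O(\sigma^2)$ for the entry $(2,2)$.

A martingale whose increments tend to zero uniformly, and whose total conditional variance converges in
probability to a constant, is asymptotically normal~\cite[Corollary~3.1]{HH80}. Apply this to linear
combinations of $S_1$ and $S_2$, after subtracting the conditional means. Along a subsequence,
$(S_1,S_2)/\delta$ converges in law to a pair of independent centered Gaussian variables. The first has
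variance at most $1$ and the second has variance $1/2$. This proves \eqref{eq.quadrant}.

\smallskip
\noindent\emph{Step 3: conclusion.}
If $C\delta^{2/3}<p_0$, the events in \eqref{eq.good} and \eqref{eq.quadrant} intersect. On the intersection,
every unit vector $\zeta$ satisfies
$$
|DG_n(0)\zeta|=1+\langle(DG_n(0)-I)\zeta,\zeta\rangle+O(\delta^{4/3}).
$$
So $|DG_n(0)\xi|\ge1+S_1+S_2-\delta\ge1+2\delta$ and $|DG_n(0)(i\xi)|\le1+S_1-S_2+\delta\le1-2\delta$. Also
$|DG_n|\le2$ and $|D^2G_n|\le1$. Undoing the rescaling gives the statement.
\end{proof}

Let $2\vartheta>0$ be the smallest angle between two of the lines $\RR\theta^j$, $0\le j\le3$. Fix
$\delta\le\vartheta/10$ as in Proposition~\ref{p.block}, and put
$$
\epsilon=\delta/10,\qquad\ell_*=\epsilon\delta\eta^{1/2}.
$$
Call a $C^2$ arc in a leaf \emph{$\ell$-flat} if its length is $2\ell$ and its curvature is at most
$\epsilon/\ell$. Its unit tangent vectors are then within $\epsilon$ of the one at its midpoint. An $\ell$-flat
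arc contains an $\ell'$-flat arc for every $\ell'<\ell$.

\begin{corollary}\label{c.flat}
For every regular $C^2$ arc $\gamma$ in a leaf, there are $j\ge0$ and $t\in E^u$ such that $U_t(F^j(\gamma))$
contains an $\ell_*$-flat arc.
\end{corollary}

\begin{proof}
The arc $\gamma$ contains an $\ell$-flat arc for some $\ell>0$. So it suffices to show that, for
$\ell\le\ell_*$, some image of any $\ell$-flat arc contains a $(1+\delta)\ell$-flat arc.

Apply Proposition~\ref{p.block} to the midpoint $x$ and the tangent vector at $x$. Along the arc,
$|Dg-Dg(x)|\le\ell/\rho\le\epsilon$. So each unit tangent vector $\zeta$ satisfies
$|Dg\,\zeta|\ge1+2\delta-3\epsilon\ge1+\delta$ and $|Dg(i\zeta)|\le1$. The image has length at least
$2(1+\delta)\ell$. Its curvature is at most
$$
\frac{\epsilon/\ell+1/\rho}{(1+\delta)^2}\le\frac{\epsilon}{(1+\delta)\ell},
$$
because $1/\rho\le\delta\epsilon/\ell$.
\end{proof}

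\subsection{Transverse intersections}

We choose $\alpha$, $L$, $\delta$, $\eta_0$ and $\cU$, in this order, so that all of the above applies to both
$A$ and $A^{-1}$. Let $f\in\cU$ have $h(f)>h(A)$. Proposition~\ref{p.model} gives two systems,
$(F,(U_t)_{t\in E^u})$ and $(F^{-1},(U'_s)_{s\in E^s})$. By the proof of Theorem~\ref{main.dichotomy}, both fall
under case (2) of Corollary~\ref{c.iteration}. Denote the conjugacies by $\Psi,\Psi'$ and the parameters by
$\eta,\eta'$.

\begin{lemma}\label{l.cross}
Let $\gamma$ and $\gamma'$ be regular $C^2$ arcs in leaves. There are two consecutive integers $n$ with the
following property. For some $j,j'\ge0$ with $j+j'=n$, some $t\in E^u$ and some $s\in E^s$, the arcs
$U_t(F^j(\gamma))$ and $U'_s(F^{-j'}(\gamma'))$ cross transversely inside a leaf of $\TT^d$.
\end{lemma}

\begin{proof}
The statement is symmetric, so assume $\eta\le\eta'$. Apply Corollary~\ref{c.flat} to $\Psi'(\gamma')$ and pull
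back by $\Psi'$. We find an arc $\gamma_1'\subset U'_s(F^{-j'}(\gamma'))$ that extends for length at least
$\ell_*/2$ on both sides of a point $y$. Its unit tangents are within $2\epsilon$ of a unit vector $\xi'$.

Next apply the corollary to $\Psi(\gamma)$, in the $\eta$-balanced system. We get an $\ell_*$-flat arc
$\gamma_0$, with midpoint $x$ and tangent $\xi$ there. At most one of the four lines $\RR A^m\xi$,
$\tau\le m\le\tau+3$, makes an angle less than $\vartheta$ with $\RR\xi'$. So there are two consecutive values of
$m$ for which the angle is at least $\vartheta$. Fix either of them.

By \eqref{eq.hit}, we may choose $t_1,\dots,t_m$ so that the reference walk from $x$ ends within
$\eta^{3/\alpha}$ of $\Psi(y)$. Let $\gamma_1=\Psi^{-1}(g^m(\gamma_0))$. By Lemma~\ref{l.compare} and
Corollary~\ref{c.iteration}(2), the point of $\gamma_1$ corresponding to $x$ is $y+e$, with
$$
|e^u|,\,|e^s|\le\eta^{3/\alpha}\qquad\text{and}\qquad|e^c|\le C\eta^{4/5}.
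$$
The arcs $U_{-e^u}(\gamma_1)$ and $U'_{e^s}(\gamma_1')$ lie in the same leaf. By \eqref{eq.beta}, their marked
points are at most $C\eta^{4/5}$ apart in that leaf.

By \eqref{eq.low}, $Dg^m$ is close to $A^m$. The derivatives of $\Psi^{-1}$, $U_{-e^u}$ and $U'_{e^s}$ are close
to the identity. So, if $\eta_0$ and $\cU$ are small, both arcs extend for length at least $\ell_*/4$ on each
side of their marked points, and their unit tangents are within $3\epsilon$ of $A^m\xi$ and $\xi'$,
respectively. Since $3\epsilon\le\vartheta/30$ and $\eta^{4/5}/\ell_*$ is as small as we wish, the arcs cross
transversely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.homoclinic}]
Let $p$ and $q$ be periodic points as in the statement. Each is a saddle for the return map of its center leaf.
Let $\gamma$ be the image under $H$ of a local unstable curve of $p$ inside its center leaf. Let $\gamma'$ be the
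image of a local stable curve of $q$. Apply Lemma~\ref{l.cross}.

Since $F^{-m}\circ U_t=U_{A^{-m}t}\circ F^{-m}$, the arc $H^{-1}(U_t(F^j(\gamma)))$ is uniformly backward
asymptotic to $f^j(p)$. So it is a $C^1$ arc of the manifold $W^u(f^j(p))$. Along it, the tangent space of that
manifold contains the tangent to the arc and the strong-unstable space of $f$. The symmetric statement holds for
$W^s(f^{-j'}(q))$. At the crossing point the two arcs span the center space. Hence $W^u(f^n(p))$ has a
transverse intersection with $W^s(q)$, for two consecutive values of $n$.

Take $q=p$ first. The set of $n\in\ZZ$ for which such an intersection exists is closed under addition, by the
inclination lemma. It is also invariant under translation by the period of $p$. So it is a subgroup containing
two consecutive integers, that is, it is $\ZZ$. Thus all the points in the orbit of $p$ are homoclinically
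related. For general $q$, the inclination lemma now gives a transverse intersection of $W^u(p)$ with $W^s(q)$.
Exchanging $p$ and $q$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main.unique}}\label{s.unique}

Every $C^\infty$ diffeomorphism has a measure of maximal entropy, by Newhouse~\cite{New89}. We prove uniqueness
and the Bernoulli property separately in the two cases of Theorem~\ref{main.dichotomy}.

\subsection{The case $h(f)=h(A)$}

If $W=\RR^d$ then $v$ is constant. Since $A-I$ is invertible, $f$ is conjugate to $A$. Its only measure of
maximal entropy corresponds to Haar measure~\cite{Ber69}, which is Bernoulli~\cite{Ktz71}.

In general, write $\TT^d=\TT_1\times\TT_2$, where $\TT_1$ is the subtorus defined by $W$. Then $f$ is conjugate
to a map
$$
(x,y)\mapsto(A_1x+\chi(y),A_2y),
$$
where $A_1$ and $A_2$ are ergodic automorphisms and $h(A_1)+h(A_2)=h(A)$. By Ledrappier, Walters~\cite{LW77},
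the entropy of an invariant measure exceeds that of its projection to $\TT_2$ by at most $h(A_1)$. So every
measure of maximal entropy projects to Haar measure on $\TT_2$.

Since $A_1$ is ergodic, the splitting theorem of Lind~\cite{Lin78} gives a measurable $\psi:\TT_2\to\TT_1$ with
$\chi=\psi\circ A_2-A_1\psi$ Haar-almost everywhere. The map $(x,y)\mapsto(x-\psi(y),y)$ sends each measure of
maximal entropy isomorphically to one for $A_1\times A_2$. Again \cite{Ber69} and \cite{Ktz71} apply.

\subsection{The case $h(f)>h(A)$}

We use two known results. The first is~\cite[Theorem~3.3]{HSX08}: every ergodic measure $\mu$ of a partially
hyperbolic diffeomorphism satisfies
\begin{equation}\label{eq.hsx}
h_\mu(f)\le\chi_u(f)+\sum_{\lambda_i^c>0}\lambda_i^c ,
\end{equation}
where the $\lambda^c_i$ are the center Lyapunov exponents and $\chi_u(f)$ is the largest volume growth rate of
a strong-unstable disk.

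The second concerns a $C^2$ diffeomorphism of a closed manifold of any dimension. Every ergodic hyperbolic
measure is homoclinically related, through its Pesin manifolds, to a hyperbolic periodic orbit with the same
unstable dimension (Katok~\cite{Kat80}, see~\cite[Section~2]{BCS22}). The relation is transitive. At most one
ergodic hyperbolic measure of maximal entropy is related to a given orbit, and it is isomorphic to the product
of a Bernoulli scheme and a finite cyclic permutation. This is due to Buzzi, Crovisier,
Sarig~\cite[Section~1.6 and Corollary~3.3]{BCS22}, using the coding of Ben Ovadia~\cite{BO18}.

In our setting $\chi_u(f)\le h(A)$. Indeed, strong-unstable leaves are graphs of bounded slope over $E^u$. By
\eqref{eq.H} below, the $n$-th image of a disk projects into $A^n$ of a fixed ball in $E^u$. The same holds for
$f^{-1}$. Apply \eqref{eq.hsx} to $f$ and $f^{-1}$. Every ergodic measure of maximal entropy then has one
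positive and one negative center exponent. So it is hyperbolic, with unstable dimension $\dim E^u+1$.

For $m\ge1$, the same is true of the ergodic measures of maximal entropy of $f^m$, as one sees by averaging them
under $f$. By Theorem~\ref{main.homoclinic}, all hyperbolic periodic orbits of $f^m$ with this unstable dimension
are homoclinically related. Hence $f^m$ has at most one ergodic measure of maximal entropy. By ergodic
decomposition, it has at most one measure of maximal entropy.

The case $m=1$ is the uniqueness statement. The general case shows that the measure is ergodic for every
iterate. So the cyclic factor is trivial and the measure is Bernoulli. This proves Theorem~\ref{main.unique}.

\section{Reducible automorphisms}\label{s.examples}

Hyperbolic automorphisms are entropy rigid by structural stability. If $A$ is ergodic, irreducible and not
hyperbolic, then $W=\RR^d$, and case (a) of Theorem~\ref{main.dichotomy} means that $f$ is conjugate to $A$.
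So Theorem~\ref{main.rigid} follows from the next statement. The examples are skew products of the kind used by
de la Llave~\cite{Lla92} in the hyperbolic setting.

\begin{proposition}
If $A$ is ergodic, reducible and not hyperbolic, then it is a $C^\infty$ limit of diffeomorphisms with the same
entropy that are not topologically conjugate to it.
\end{proposition}

\begin{proof}
Choose a rational invariant subspace $W_0$ on which $A$ is irreducible and not hyperbolic. Then
$W_0\neq\RR^d$. Take a non-zero integer linear form $k$ vanishing on $W_0$ and a non-zero $e\in W_0\cap E^c$. For
small $\epsilon>0$ let
$$
f(x)=Ax+\epsilon\cos(2\pi k(x))\,e .
$$
Then $h(f)=h(A)$, by~\cite[Theorem~19]{Bow71} as before.

Suppose that a homeomorphism conjugates $f$ to $A$. Its linear part commutes with $A$, so we may assume that it
has the form $\id+u$ with $u$ periodic. Let $\tilde u$ be the average of $u$ over the cosets of the subtorus
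defined by $W_0$. Averaging the conjugacy equation shows that
$$
\tilde u(Ax)-A\tilde u(x)+\epsilon\cos(2\pi k(x))\,e
$$
is constant. Let $u_j$ be the Fourier coefficient of $\tilde u$ at $k\circ A^j$. By ergodicity, the forms
$\pm k\circ A^j$ are all distinct. So $u_j\to0$ as $|j|\to\infty$, and
$$
u_{j-1}=Au_j\quad\text{for }j\neq0,\qquad Au_0-u_{-1}=\epsilon e/2 .
$$
The first relation forces $u_0\in E^u\otimes\CC$ and $u_{-1}\in E^s\otimes\CC$. This contradicts the second.
\end{proof}

\appendix

\section{Regularity along the center}

\subsection{Compositions}

Consider maps $G=R+\varphi$, where $R$ is affine with linear part a power of $A$, and $\varphi:\TT^d\to E^c$ has
bounded derivatives along leaves up to order $L$. The following estimates are standard. We include the proof
because the constants must not depend on the number of factors.

\begin{lemma}\label{l.composition}
\begin{enumerate}
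\item We have $[\psi\circ G]_\gamma\le\operatorname{Lip}(R)^\gamma[\psi]_\gamma+|\psi|_1[\varphi]_\gamma$, also
when $G$ depends on a parameter. If $|DG|\le2$, then $|\psi\circ G|_L\le C(|\psi|_L+|\psi|_1|G|_L)$.
\item If $G=G_n\circ\dots\circ G_1$ and $\sum|\varphi_i|_1\le c$, then $|DG|\le2$ and
$|G|_L\le C\sum|\varphi_i|_L$.
\item If $|\varphi|_1\le c$, then $\id+\varphi$ is a homeomorphism. Its inverse $\id+\chi$ satisfies
$|\chi|_1\le2|\varphi|_1$, $[\chi]_\gamma\le2[\varphi]_\gamma$ and $|\chi|_L\le C|\varphi|_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The H\"older estimate holds because $\varphi(x)-\varphi(y)\in E^c$. The derivative $D^L(\psi\circ G)$ is a sum of
terms $D^j\psi(D^{i_1}G,\dots,D^{i_j}G)$ with $i_1+\dots+i_j=L$. Interpolate each factor between orders $1$ and
$L$, and let $s=(j-1)/(L-1)$. The term is then bounded by $C|\psi|_L^s(|\psi|_1|G|_L)^{1-s}$. This proves (1).

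Let $G'=G_{i-1}\circ\dots\circ G_1$. Since $R_i$ is an isometry on leaves, (1) gives
$$
|G_i\circ G'|_L\le(1+C|\varphi_i|_1)|G'|_L+C|\varphi_i|_L,
$$
and (2) follows by induction. In (3), $\id+\varphi$ is a diffeomorphism of each leaf. The estimates follow by
applying those of (1) to $\chi=-\varphi\circ(\id+\chi)$ and absorbing the terms with the factor $|\varphi|_1$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.model}}

Write $f=A+\varphi$ with $\varphi$ periodic and $C^{L+1}$-small. Define
$$
H(x)=x+\sum_{n\ge0}A^{-n-1}\varphi^u(f^n(x))-\sum_{n\ge1}A^{n-1}\varphi^s(f^{-n}(x)).
$$
Then
\begin{equation}\label{eq.H}
H\circ f=AH+\varphi^c,\qquad H(x)^c=x^c,\qquad|H-\id|_0\le1/4 .
$$
The map $H$ is the only one at bounded distance from the identity that preserves $x^c$ and intertwines $f$ with
$A$ modulo $E^c$. So the same $H$ is obtained from $f^{-1}$. The terms of the series decay exponentially and
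their Lipschitz constants grow at most exponentially. Hence $H$ is H\"older continuous.

Let $0<|x-y|\le1$. If the center component of $x-y$ is the largest, then $|H(x)-H(y)|\ge c|x-y|$. If the
unstable component is the largest, it remains so under iteration of $f$, and it grows at a uniform exponential
rate. It exceeds $1$ after $n\le C(1+|\log|x-y||)$ steps. Then \eqref{eq.H} gives $|A^n(H(x)-H(y))^u|\ge1/2$.
The stable case is symmetric. So $H$ is injective, hence a homeomorphism, and $H^{-1}$ is $\alpha_0$-H\"older.
These estimates only involve a fixed $C^1$-neighborhood of $A$, so $\alpha_0$ and the H\"older constant depend
only on $A$.

The foliation by leaves is smooth and normally hyperbolic of every order for $A$. By~\cite[Sections~6
and~7]{HPS77}, $f$ has an invariant center foliation whose leaves are entire graphs over $E^c$, with small slope
and uniformly bounded derivatives up to order $L+1$. Two points in one center leaf separate at an arbitrarily
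small exponential rate, in both directions of time. By \eqref{eq.H}, their images under $H$ differ by a vector
of $E^c$. Thus the restriction of $H^{-1}$ to a leaf is the parametrization of a center leaf as a graph.

Consequently $F=A+v$, with $v=\varphi^c\circ H^{-1}$. Given $\epsilon>0$, we have $[v]_{\alpha_0}\le\epsilon$
and $|v|_j\le\epsilon$ for $j\le L+1$, if $f$ is close enough to $A$.

To construct the action, let
$$
U_t^n(x)=F^n\big(F^{-n}(x)+A^{-n}t\big)=x+t+\beta^n_t(x).
$$
The point $F(F^{-1}(y)+s)$ differs from $y+As$ by a vector of $E^c$ of length at most $\epsilon|s|^{\alpha_0}$.
Also, $F$ is $(1+\epsilon)$-Lipschitz along leaves. Hence
\begin{equation}\label{eq.cauchy}
|\beta_t^{n+1}-\beta_t^n|_0\le\epsilon(1+\epsilon)^n\lambda^{\alpha_0n}|t|^{\alpha_0}
\le\epsilon\lambda^{\alpha_0n/2}|t|^{\alpha_0}.
\end{equation}
So $U_t=\lim U_t^n$ exists. The identities $U^n_{t+s}=U^n_t\circ U^n_s$ and $F\circ U^n_t=U^{n+1}_{At}\circ F$
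pass to the limit.

By the chain rule, $|\beta^n_t|_{L+1}\le Ce^{C\epsilon n}$. Interpolate between this bound and
\eqref{eq.cauchy}. If $\epsilon$ is small in terms of $L$, then $\beta_t^n$ converges in $C^L$ along leaves, and
$|\beta_t|_j\le C\epsilon^{1/(L+1)}$ for $j\le L$ and $t\in B$.

Finally, Lemma~\ref{l.composition} shows that $\beta^n$ is $\alpha_0$-H\"older on $B\times\TT^d$ with constant
$e^{C_0n}$, where $C_0$ depends only on $A$. By \eqref{eq.cauchy}, the values of $\beta$ at two points a distance
$\ell$ apart differ by at most $e^{C_0n}\ell^{\alpha_0}+C\lambda^{\alpha_0n/2}$, for every $n$. Optimizing in
$n$ gives $[\beta]_\alpha\le C$, with $\alpha\in(0,\alpha_0)$ depending only on $A$. Since
$w_t=A\beta_t+v\circ U_t$, the bounds on $K$ and $\omega$ follow. \qed

\end{document}
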